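\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{convention}[theorem]{Convention}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cM}{\mathcal M}
\newcommand{\cB}{\mathcal B}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\Gr}{\mathsf G}
\newcommand{\fm}{\mathfrak m}
\newcommand{\p}{\partial}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1\mid #2\rangle}
\newcommand{\jb}[1]{\langle #1\rangle}
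\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\numberwithin{equation}{section}

\begin{document}

\title[Complete integrability of (INLS) on $L^2(\mathbb T)$]{Complete integrability of the intermediate nonlinear Schr\"odinger equation on $L^2(\mathbb T)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a nonlinear Fourier transform for the defocusing intermediate nonlinear Schr\"odinger equation on the torus, at every depth $0<h\le\infty$, for data of any size and without a Hardy space assumption. It is a norm-preserving homeomorphism from $L^2(\T)$ onto $\ell^2(\Z)$, it respects every Sobolev space $H^s$ with $s\ge0$, and it turns the flow into a rotation. It follows that the equation is globally well-posed in $H^s(\T)$ for $s\ge\frac12$ and ill-posed for $0\le s<\frac12$. The only obstruction is a divergent constant phase velocity. Once it is removed, the flow extends to the critical space $L^2(\T)$. All orbits are precompact and almost periodic in time. The case $h=\infty$ is the Calogero--Sutherland DNLS equation, for which such coordinates were recently constructed on the Hardy space.
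\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We study the defocusing intermediate nonlinear Schr\"odinger equation on $\T=\R/2\pi\Z$,
\begin{equation}\label{INLS}\tag{INLS}
 i\p_tu+\p_x^2u+2iu\,\p_xK(D)(|u|^2)=0,\qquad D=-i\p_x,\quad K(\xi)=\frac1{1-e^{-2h\xi}},
\end{equation}
where the symbol $\xi K(\xi)$ is extended continuously to $\xi=0$. Pelinovsky \cite{P} derived it for the envelope of a packet of internal waves in a fluid of depth $h$. For $h=\infty$ we read $K(D)$ as the Szeg\H{o} projection $\Pi$ onto the Hardy space $L^2_+(\T)$ of nonnegative frequencies. The equation is then the Calogero--Sutherland DNLS equation.

On the line, the dilation $u\mapsto\sqrt\mu\,u(\mu^2t,\mu x)$ changes the depth and keeps the mass, so the critical space is $L^2$. On the torus, Chapouto--Forlano--Laurens \cite{CFL2} proved local well-posedness in $H^s$ for $s\ge\frac12$. They obtained global solutions in $H^1$, and for small mass when $\frac12\le s<1$. They left open whether the smallness is needed, and what happens for $0\le s<\frac12$.

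Badreddine \cite{B2} recently constructed global Birkhoff coordinates under two restrictions: the depth is infinite, and $u$ lies in $L^2_+(\T)$. The fluid model has neither restriction, and at finite depth $L^2_+$ is not even invariant. The aim of this paper is to remove both.

\medskip
At finite depth the eigenvalues of a Lax operator are replaced by a curve, in general of infinite genus. It consists of the $(\la,k)\in\C^2$ for which
\begin{equation}\label{eq:sp}
 (D-\la)f+u\phi=0,\qquad \bar uf=(1-e^{-2h(D+k)})\phi
\end{equation}
has a nonzero periodic solution. Put $a=\pi/2h$. We show that $E=\la+k$ maps the part $0<\Im k<a$ of the curve, modulo its translation symmetry, conformally onto the half-plane $\Im E<a$ slit along real intervals. The slits are separated by \emph{gaps} $G_n$, $n\in\Z$, some of which may be empty. The coordinates are
\begin{equation}\label{eq:zeta}
 \Phi(u)=(\zeta_n(u))_{n\in\Z},\qquad \zeta_n=\sqrt{I_n}\,e^{i\varphi_n},\qquad I_n=\frac1a\int_{G_n}\Im k\,dE,
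\end{equation}
where $\varphi_n$ is the phase jump across $G_n$ of a normalised solution of \eqref{eq:sp} (Convention~\ref{conv}). For $h=\infty$ they are defined in \S\ref{ss:inf}. Write $\ell^2_s$ for the sequences with $\sum\jb n^{2s}|\zeta_n|^2<\infty$.

\begin{theorem}[Birkhoff map]\label{thm:A}
Let $0<h\le\infty$. The map $\Phi:L^2(\T)\to\ell^2(\Z)$ is a homeomorphism and $\|\Phi(u)\|_{\ell^2}=\|u\|_{L^2}$. For each $s\ge0$ it restricts to a homeomorphism $H^s(\T)\to\ell^2_s$. For $h=\infty$ its restriction to $L^2_+(\T)$ is the map of \cite{B2}.
\end{theorem}

In particular the quantity
\[
 \cR(u):=2\sum_{m<0}|m|\,I_m(u)
\]
is finite and continuous on $H^{1/2}(\T)$.

\begin{theorem}[Linearization of the flow]\label{thm:B}
Let $0<h\le\infty$. There are real functions $\omega_n$ of the actions $I=(I_m)$, continuous in the $\ell^1$ topology on $\{I_n>0\}$, with the following property. For $s\ge\frac12$ and $u_0\in H^s(\T)$, the solution of \eqref{INLS} is global and
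\begin{equation}\label{eq:rot}
 \zeta_n(u(t))=e^{-i(\omega_n+\cR(u_0))t}\,\zeta_n(u_0),\qquad n\in\Z,\ t\in\R .
\end{equation}
\end{theorem}

\begin{remark}
If $I_n=0$, both sides of \eqref{eq:rot} are zero. For $h=\infty$ one has $\omega_n+\cR=n^2+2\sum_{m<n}(n-m)I_m$. For $h<\infty$ the frequencies are obtained from a linear Dirichlet problem, see \eqref{eq:omega}. As in \cite{B2}, ``Birkhoff map'' means a homeomorphism that linearizes the flow. We do not prove that $\Phi$ is analytic or symplectic.
\end{remark}

The two theorems answer both questions of \cite{CFL2} for \eqref{INLS}.

\begin{corollary}[Sharp well-posedness]\label{cor:wp}
Let $0<h\le\infty$.
\begin{enumerate}
\item[(i)] For $s\ge\frac12$, \eqref{INLS} is globally well-posed in $H^s(\T)$.
\item[(ii)] For every $s\ge0$, the renormalised flow $\mathsf S(t)u_0:=e^{it\cR(u_0)}u(t)$ extends from smooth data to a continuous flow $\R\times H^s\to H^s$.
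\item[(iii)] For $0\le s<\frac12$, every $u_0\in H^s$ is the $H^s$-limit of smooth data whose solutions tend to $0$ in $\cD'(\R\times\T)$. Thus, for any $T>0$, the solution map has no extension $H^s\to C([0,T];\cD'(\T))$ that is continuous at a nonzero datum.
\end{enumerate}
\end{corollary}

\begin{corollary}[Precompactness and almost periodicity]\label{cor:ap}
For $s\ge\frac12$, every $H^s$ solution has a precompact orbit in $H^s$ and is Bohr almost periodic with values in $H^s$. The same is true of $t\mapsto\mathsf S(t)u_0$ for every $s\ge0$.
\end{corollary}

\begin{corollary}[Finite-gap potentials]\label{cor:fg}
The set $\mathcal U_J=\{u:I_n(u)=0\text{ for }|n|>J\}$ consists of smooth functions, is homeomorphic to $\C^{2J+1}$, and is filled by quasi-periodic solutions. The union of the $\mathcal U_J$ is dense in every $H^s(\T)$, $s\ge0$.
\end{corollary}

\medskip
\noindent\textbf{Strategy of the proof.}
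We use no explicit formula and no explicit finite-gap solutions. A family of self-adjoint operators and a localised virial identity give compactness at any mass (\S\ref{S:2}). A Green identity and a count of zeros give the conformal picture above, and a comparison principle shows that the actions determine the curve (\S\ref{S:3}). The solutions of \eqref{eq:sp} form a line bundle over the slit domain, and the angles are its holonomies. The main analytic point is to bound the curvature of this bundle uniformly as gaps close (\S\ref{S:4}). Injectivity follows from a Cauchy formula on the curve, and surjectivity from invariance of domain (\S\ref{S:5}). The flow changes the norm of a solution of \eqref{eq:sp} by an amount known up to a bounded error, and the maximum principle then forces the angles to move linearly (\S\ref{S:6}).

\medskip
\noindent\textbf{Related work and remarks.}
The system \eqref{eq:sp} is the Bloch form of the spectral problem that Pelinovsky--Grimshaw \cite{PG} introduced on the line. Eliminating $\phi$ gives the Bloch fibres of the Lax operator of \cite{CFL1}. It is observed in \cite{CFL2} that the direct transcription of that operator to $\T$ fails because of the zero mode. The parameter $k$ repairs this, and plays the role of Krichever's spectral parameter for the elliptic Calogero--Moser system \cite{Kr}. For the Hardy space theory at $h=\infty$ see \cite{B1,B2,GL,KMV}, and see \cite{CL} for blow-up in the focusing case.

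Birkhoff coordinates are known for the defocusing cubic NLS \cite{GrK} and for the Benjamin--Ono equation \cite{GK}. Several of our tools have classical models. Describing periodic spectra by conformal maps goes back to Marchenko--Ostrovskii \cite{MO}. Angles appear as characters of a slit domain in Sodin--Yuditskii \cite{SY}. Proposition~\ref{prop:unique} was suggested by the convex variational problem of Nekrasov--Okounkov \cite{NO}. The kernel in \S\ref{ss:inj} is an analogue of the Szeg\H{o} kernel \cite{F}, and the numbers $b_n$ of \S\ref{ss:high} are analogues of the adapted Fourier coefficients of \cite{Po}. Virial identities for eigenfunctions are used in \cite{GL,B2}, and ill-posedness through a divergent phase appears in \cite{GO}. Passing from finite-gap potentials to $L^2$ by properness follows \cite{GK,B2}. The case $h<\infty$ does not use the results of \cite{B2}. The case $h=\infty$ does.

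\medskip
\noindent\textbf{Organization of the paper.}
Section~\ref{S:2} treats the self-adjoint Lax operators, and Section~\ref{S:3} the curve and the actions. Section~\ref{S:4} defines $\Phi$. Section~\ref{S:5} proves Theorem~\ref{thm:A}. Section~\ref{S:6} proves Theorem~\ref{thm:B} and the corollaries.

\section{Notation and preliminaries}\label{S:2}

Integrals over $\T$ are taken against $dx/2\pi$. We write $\ip fg=\int f\bar g$, $\|\cdot\|$ for the $L^2$ norm, $M=\|u\|^2$, $Sf=e^{ix}f$ and $\jb E=(1+|E|^2)^{1/2}$. We use the following local theory. The equation of \cite{CFL2}, with $\beta=1$ and $\gamma=0$, differs from ours by time reversal and a factor $e^{iMt/h}$.

\begin{theorem}[{\cite[Thm.~1.1]{CFL2}}]\label{thm:lwp}
For $0<h\le\infty$ and $s\ge\frac12$, \eqref{INLS} is locally well-posed in $H^s(\T)$. The time of existence $T$ depends only on $h$ and $\|u_0\|_{H^s}$, and the solution map is continuous into $C([-T,T];H^s)$. For $s\ge1$ the solution is unique in that space.
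\end{theorem}

\subsection{The self-adjoint Lax operators}
Let $F(\xi)=K(\xi+ia)=(1+e^{-2h\xi})^{-1}$ if $h<\infty$, and $F(\xi)=\min(1,\max(0,1+\xi))$ if $h=\infty$. For $u\in L^2(\T)$ and $\xi\in\R$ set
\[
 L(\xi)=D+uF(D+\xi)\bar u:\ W^{1,1}(\T)\to L^1(\T).
\]
Multiplication by $\bar u$ is compact from $W^{1,1}$ to $L^2$, so $L(\xi)\pm i$ is Fredholm of index $0$. It is injective by symmetry, hence invertible. Therefore $L(\xi)$ is self-adjoint on $\{f\in W^{1,1}:L(\xi)f\in L^2\}$, with a compact resolvent that is norm-continuous in $(u,\xi)$. Moreover
\begin{equation}\label{eq:cov}
 S^{-1}L(\xi)S=L(\xi+1)+1,\qquad L'(\xi)=\sum_mF'(m+\xi)\ip{\cdot}{S^mu}S^mu\ge0 .
\end{equation}

\begin{lemma}\label{lem:L}
The eigenvalues of $L(\xi)$ are simple and equal to $\la_n(\xi)=n+\Lambda(\xi+n)$, $n\in\Z$, where $\Lambda$ is nondecreasing, $\Lambda(-\infty)=0$ and $\Lambda(+\infty)=M$. There are unique unit eigenfunctions $f_n(\xi)=S^nf_0(\xi+n)$, absolutely continuous in $\xi$, with $\ip{f_0'}{f_0}=0$ and $f_0(-\infty)=1$. Both $\Lambda(\xi)$ and $f_0(\xi)$ depend continuously on $u\in L^2$.
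\end{lemma}

\begin{proof}
As $\xi\to-\infty$, $F(D+\xi)\to0$ strongly. By compactness $L(\xi)\to D$ in norm, uniformly for $u$ in compact sets. Label the eigenvalues in increasing order, as continuous functions with $\la_n(-\infty)=n$. By \eqref{eq:cov} they are nondecreasing, and $\la_n(\xi+1)+1=\la_{n+j}(\xi)$ for a fixed $j$. Letting $\xi\to-\infty$ gives $j=1$. This is the stated formula with $\Lambda=\la_0$, and it gives $\la_{n+1}-\la_n\ge1$. Integrating
\[
 \sum_n\Lambda'(\xi+n)=\operatorname{tr}L'(\xi)=M\sum_mF'(m+\xi)
\]
over $[0,1]$ gives $\Lambda(+\infty)=M$. If $\ip{f_0'}{f_0}=0$, the Cauchy--Schwarz inequality for $L'\ge0$ yields
\[
 \|f_0'\|^2=\sum_{n\ne0}\frac{|\ip{L'f_0}{f_n}|^2}{|\la_n-\la_0|^2}\le\Lambda'(\xi)\sum_{n\ne0}\frac{\Lambda'(\xi+n)}{n^2}.
\]
So $\int_{-\infty}^\xi\|f_0'\|\lesssim(M\Lambda(\xi))^{1/2}$, and $f_0$ converges at $-\infty$ to a unimodular constant, which we take to be $1$. The convergence is uniform on compact sets of $u$, and continuity follows.
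\end{proof}

\subsection{A compactness criterion}

\begin{lemma}\label{lem:cpt}
The unit eigenfunctions of $L(\xi)$ for which $\|u\|$, $\xi$ and the eigenvalue stay in bounded sets form a precompact subset of $L^2$.
\end{lemma}

\begin{proof}
Take a sequence of such eigenfunctions $f^j$, with data $u_j,\xi_j$, and put $w_j=\bar u_jf^j$. After extraction $\xi_j$ converges, and $|u_j|^2$, $|f^j|^2$, $w_j$ converge weakly to finite measures $\mu$, $\mu'$, $w$.

Off the diagonal, the kernel of $F=F(D+\xi)$ is $(1-e^{i(x-x')})^{-1}$ plus a continuous function. Hence, for smooth real $b$, the operator $i[F,b]$ has a continuous kernel $B$ with
\[
 B(x,x)=b'(x),\qquad |B(x,x')|\lesssim\min\bigl(\|b'\|_\infty,\ \|b\|_\infty/\operatorname{dist}(x,x')\bigr).
\]
The identity $\Im\ip{Lf^j}{bf^j}=0$ gives, in the limit,
\[
 \int b'\,d\mu'+\iint B(x,x')\,dw(x')\,d\bar w(x)=0 .
\]
Take $b=(x-x_0)\chi((x-x_0)/\eps)$ with a bump $\chi$ equal to $1$ near $0$, and let $\eps\to0$. Dominated convergence gives $\mu'(\{x_0\})+|w(\{x_0\})|^2=0$. So $\mu'$ has no atoms.

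Now let $\chi$ be a cutoff supported in a short closed arc $A$. The eigenvalue equation and the boundedness of the kernel of $[F,\chi]$ give
\[
 \|\chi f^j\|_\infty\le2\pi\|D(\chi f^j)\|_{L^1}\le C_\chi+2\pi\|u_j\|\,\|u_j\|_{L^2(A)}\|\chi f^j\|_\infty .
\]
The last term is absorbed when $\mu(A)$ is small. Thus $f^j$ is locally bounded in $W^{1,1}$ outside a finite set. Since $\mu'$ does not charge that set, a subsequence converges in $L^2$.
\end{proof}

Let $\nu_u$ be the image of the measure $d\Lambda$ under $\xi\mapsto\xi+\Lambda(\xi)$. It has mass $M$. By \eqref{eq:cov}, $\Lambda'(\xi)=\sum_mF'(\xi+m)|\ip u{f_{-m}(\xi+m)}|^2$. Hence, for Borel $w\ge0$,
\begin{equation}\label{eq:nu}
 \int w\,d\nu_u=\int_\R F'(\xi)\,\ip{w(L(\xi)+\xi)u}{u}\,d\xi .
\end{equation}

\begin{proposition}\label{prop:cpt}
Let $s\ge0$. A set $Q\subset L^2$ is a precompact subset of $H^s$ if and only if the measures $\jb E^{2s}d\nu_u(E)$, $u\in Q$, are bounded and tight.
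\end{proposition}

\begin{proof}
Let $s=0$. Necessity follows from Lemma~\ref{lem:L} and Dini's theorem. Conversely, given $\eps>0$, \eqref{eq:nu} provides $T$ such that each $u\in Q$ is within $\eps$ of $1_{[-T,T]}(L(\xi))u$ for some $\xi\in[-1,0]$. This vector is a bounded combination of at most $2T+1$ eigenfunctions, so Lemma~\ref{lem:cpt} applies.

Let $s>0$. Either condition now implies that $Q$ is precompact in $L^2$. Call $r$ \emph{admissible} if $\|\jb{L(\xi)}^rf\|\asymp\|f\|_{H^r}$ uniformly in $u\in Q$ and $\xi\in\R$.

Every $0\le r<\frac12$ is admissible. Indeed, the norm of $(D-i\mu)^{-1}u:L^2\to L^\infty$ tends to $0$ as $\mu\to\infty$, uniformly on $Q$. So $\|f\|_\infty\lesssim\mu^{-1/2}\|(L-i\mu)f\|$ for large $\mu$. For dyadic $T,T'$ put $X=1_{[T,2T)}(\jb D)\,1_{[T',2T')}(\jb L)$. Since $L-D$ is bounded from $L^\infty$ to $L^1$, we get $\|DX-XL\|\lesssim\sqrt{TT'}$. Hence $\|X\|^2\lesssim\min(T/T',T'/T)$, and Schur's test proves the claim.

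If $Q$ is bounded in $H^{1/4}\subset L^4$, then $L-D$ is bounded from $L^\infty$ to $L^2$, so every $r\le1$ is admissible. If $Q$ is bounded in $H^m$ for an integer $m\ge1$, then $L-D$ is bounded on $H^j$ for $0\le j\le m$, so every $r\le m+1$ is admissible.

For admissible $r\ge s$ and $T\ge1$ let $w_T(E)=\jb E^{2s}\min(1,\jb E/T)^{2(r-s)}$. For any self-adjoint $A$,
\[
 \ip{w_T(A)u}u\asymp\inf_{u=u'+u''}\bigl(\|\jb A^su'\|^2+T^{2(s-r)}\|\jb A^ru''\|^2\bigr).
\]
As $F'$ decays exponentially, \eqref{eq:nu} gives $\int w_T\,d\nu_u\asymp\sum_nw_T(n)|\hat u(n)|^2$ uniformly in $T$. Using this with $T=1$ and the exponents $\frac14,1,2,\dots$ in turn, we see that under either condition some $r>s$ is admissible. Both conditions then say that these quantities are bounded and tend to $0$ as $T\to\infty$, uniformly on $Q$.
\end{proof}

\section{The spectral curve and the actions}\label{S:3}

From here to the end of \S\ref{ss:surj}, $h<\infty$ and $u\ne0$. Constants and limits are uniform for $u$ in compact subsets of $L^2\setminus\{0\}$.

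\subsection{Spectral identities}
For $P=(\la,k)\in\C^2$ write
\[
 E=\la+k=\eta+iy,\qquad v=\Im k,\qquad p=-\Im\la=v-y .
\]
Let $\mathcal H=\{\phi\in L^2:e^{-2hD}\phi\in L^2\}$. The operator
\[
 \cD(P)(f,\phi)=\bigl((D-\la)f+u\phi,\ \bar uf-\phi+e^{-2h(D+k)}\phi\bigr)
\]
from $W^{1,1}\times\mathcal H$ to $L^1\times L^2$ is entire in $P$. Up to the compact term $\bar uf$ it is triangular, so it is Fredholm of index $0$. We record an element of its kernel as
\[
 \psi=(f,g)\in L^2\oplus L^2,\qquad g=\sqrt{2h}\,e^{-h(D+k)}\phi,
\]
and call it a \emph{solution at $P$}. If $f$ or $g$ vanishes, the other is a multiple of an exponential, and $u\neq0$ forces $\psi=0$.

Let $\cC$ be the set of $P$ with a nonzero solution, and $\cC^+=\cC\cap\{0<v<a\}$. If $\psi$ is a solution at $P$, then $S\psi$ is a solution at $\sigma P:=(\la+1,k-1)$, and $(f,-g)$ is a solution at $(\la,k+2ia)$. The formal adjoint of $\cD(P)$ is $\cD(\bar P)$. Since both have index $0$, $\ker\cD(\bar P)$ is the annihilator of the range of $\cD(P)$, and $\cC$ is invariant under conjugation. Solutions at $\bar P$ are written $\psi^*=(f^*,g^*)$.

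For solutions at $P$ and $P'$, the relation $\ip{Df}{f'}=\ip f{Df'}$ becomes
\begin{equation}\label{eq:green}
 (\la-\bar\la')\ip f{f'}+h^{-1}\sinh\bigl(h(k-\bar k')\bigr)\ip g{g'}=0 .
\end{equation}
In particular
\begin{equation}\label{eq:diss}
 2h\,p\,\|f\|^2=\sin(2hv)\,\|g\|^2 .
\end{equation}
Thus on $\cC$ the numbers $p$ and $v$ have the same sign when $|v|<a$, and $p=0$ when $v\in\{0,a\}$. Next, $2\sinh(h(D+k))g=\sqrt{2h}\,\bar uf$, and the Fourier coefficients of $\bar uf$ are at most $\|u\|\|f\|$. Hence
\begin{equation}\label{eq:gf}
 \|(D+k)g\|\lesssim\|f\|\qquad(|v|\le a).
\end{equation}
By \eqref{eq:diss} and \eqref{eq:gf} we can fix $Y>4a$ such that, on $\cC\cap\{|v|\le a,\ |\Re k|\le\frac12\}$,
\begin{equation}\label{eq:deep}
 |k|+\frac{\|\psi-(0,\hat g(0))\|}{\|\psi\|}\le C|y|^{-1/2}\le\frac1{10}\qquad\text{for }|y|\ge Y/2 .
\end{equation}

We use the Lyapunov--Schmidt reduction in the following form. Let $\psi_1,\dots,\psi_d$ be a basis of solutions at $P_0$, and $\psi_1^*,\dots,\psi_d^*$ one at $\bar P_0$. For nearby potentials and nearby $P$, the solutions are the vectors $\sum c_j\psi_j(P)$ with $\cM(P)c=0$. Here $\psi_j(P)$ and the $d\times d$ matrix $\cM$ are holomorphic in $P$ and smooth in $u$. At the base point $\psi_j(P_0)=\psi_j$, $\cM=0$ and
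\begin{equation}\label{eq:dM}
 d\cM_{ij}=-\ip{f_j}{f_i^*}\,d\la-\ip{g_j}{g_i^*}\,dk .
\end{equation}
If $P_0$ is real we take $\psi_j^*=\psi_j$, and $\cM$ is Hermitian for real $P$.

\subsection{Uniformization}
Define
\begin{gather*}
 \Sigma=E(\cC\cap\R^2),\qquad\Gamma=\R+ia,\qquad\Omega=\{y<a\}\setminus\Sigma,\\
 \Omega_+=\{0<y<a\},\qquad\Omega_-=\{y<0\}.
\end{gather*}

\begin{proposition}\label{prop:unif}
\textup{(i)} The map $E:\cC^+/\sigma\to\Omega$ is biholomorphic. At each point of $\cC^+$ the solutions form a line, and $\ip f{f^*}\ne\ip g{g^*}$.

\textup{(ii)} Near a real point, $\cC$ is a union of branches parametrised real-analytically by $z=k-\la$, on which $\cC^+$ is given by $\Im z>0$. There is either one branch with $dE/dz\ne0$, or one branch on which $E$ has a nondegenerate critical point (an \emph{edge}), or two branches on which $dE/dz$ has opposite signs (a \emph{node}). The number of branches is the dimension of the solution space.
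\end{proposition}

\begin{proof}
Fix $E\notin\Sigma\cup\Gamma$. By \eqref{eq:diss}, $\cD(E-k,k)$ is invertible for $v\in\{0,a\}$. Count the $k$ modulo $1$ with $(E-k,k)\in\cC^+$, with multiplicity the order of the zero of $\det\cM(E-k,k)$. By the operator Rouch\'e theorem \cite{GS}, the count is locally constant in $(E,u)$. Since $L^2\setminus\{0\}$ is connected, for $y\notin\{0,a\}$ we may compute it for a small constant $u$. It is then the number of zeros of
\begin{equation}\label{eq:const}
 (k-E)(1-e^{-2hk})+|u|^2
\end{equation}
in $0<\Im k<a$. The candidates are $k\approx E$ and $k\approx|u|^2/(2hE)$. So the count is $0$ for $y>a$, and it is $1$ on $\Omega_\pm$, hence on $\Omega$. Multiplicity one means $d=1$ and, by \eqref{eq:dM}, $\ip f{f^*}\ne\ip g{g^*}$.

At a real point choose an orthonormal basis with $\ip{f_j}{f_i}=\tau_j\delta_{ij}$, where $0<\tau_j<1$. In coordinates centred at that point, $\cM=-\operatorname{diag}(k-\tau_jz)$ to first order. So $\det\cM$ has $d$ small roots $k(z)$. They are real for real $z$ by \eqref{eq:diss}, because $\Im z=v+p$. Their Puiseux series are therefore power series, with $dk/dz=\tau_j$ and $dE/dz=2\tau_j-1$ at $z=0$. On each branch $E$ is nonconstant, since by the analytic Fredholm theorem only a discrete set of $k$ lies over a real $E$. The upper half-discs of the branches lie in $\cC^+$, so together they cover each nonreal $E$ at most once. This leaves the three cases of (ii).

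Finally, a point of $\cC^+$ persists when $E$ is perturbed. One over $\Gamma$ would contradict the count $0$. One over $\Sigma$, together with a branch from (ii), would contradict the count $1$.
\end{proof}

The points of $\cC$ with $v=a$ are the $\sigma$-translates of $(\Lambda(\xi),\xi+ia)$, and there $E=\xi+\Lambda(\xi)+ia$ is an analytic parametrisation of $\Gamma$. So each boundary point of $\Omega$, the two sides of a slit being distinguished, has a half-disc chart in which $P$ and the line of solutions extend holomorphically across the diameter. The edges and nodes are discrete.

The function $v$ is harmonic on $\Omega$ and continuous on $\overline\Omega$. It equals $0$ on $\Sigma$ and $a$ on $\Gamma$, and it is locally $\frac12$-H\"older. On $\Omega_\pm$ we fix the branches $P_\pm=(\la_\pm,k_\pm)$ by
\[
 \la_+=\Lambda(\xi)\ \text{ on }\Gamma,\qquad k_-\to0\ \text{ as }y\to-\infty .
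\]
They extend continuously to $\R$, where we put $N=k_+-k_-$. On each component of $\R\setminus\Sigma$, $N$ is a constant integer. On the interior of $\Sigma$ we have $k_+'>0>k_-'$, so $N$ is strictly increasing there. The $n$th \emph{gap} $G_n$ is the interior of $N^{-1}(n)$, and $I_n$ is defined by \eqref{eq:zeta}. On $G_n$ we have $P_-=\sigma^nP_+$.

\subsection{The actions}

\begin{proposition}[Trace formula]\label{prop:trace}
We have $\sum_nI_n=M$ and
\begin{equation}\label{eq:rep}
 \la_+(E)=\frac1a\int_\R K(E-\eta')v(\eta')\,d\eta',\qquad k_-(E)=\frac1\pi\int_\R\frac{v(\eta')}{E-\eta'}\,d\eta' .
\end{equation}
Moreover $|N(\eta)-\eta|\le C_h(1+M)$. The maps $u\mapsto v|_\R\in L^1$ and $u\mapsto I\in\ell^1$ are continuous.
\end{proposition}

\begin{proof}
On $\Omega_+$, $p$ is bounded and harmonic, with values $v$ on $\R$ and $0$ on $\Gamma$. The Poisson kernel of the strip is $-a^{-1}\Im K$. Hence $\la_+'(\eta+ia)=a^{-1}(F'*v)(\eta)$, that is,
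\begin{equation}\label{eq:nuv}
 d\nu_u=a^{-1}(F'*v)\,d\eta .
\end{equation}
Integration gives $M=a^{-1}\int v=\sum I_n$ and the first formula in \eqref{eq:rep}. The second is Poisson's formula in $\Omega_-$. By \eqref{eq:rep}, the convolution of $\eta-N=\la_++k_-$ with a fixed bump function is $O(M)$. As $N$ is monotone, the pointwise bound follows.

Let $u_j\to u$. Limits of points of $\cC(u_j)$ lie on $\cC(u)$, so $v_j\to v$ pointwise on $\R$. The integrals converge, so $v_j\to v$ in $L^1$. The branches $P_\pm$ converge by the implicit function theorem, so each compact subset of $G_n(u)$ lies in $G_n(u_j)$ for large $j$. Thus $\liminf I_n(u_j)\ge I_n(u)$. The sums converge, so $I(u_j)\to I(u)$ in $\ell^1$.
\end{proof}

By \eqref{eq:nuv} and the bound on $N$, $\nu_u$ is a sum of measures of masses $I_n$ which decay exponentially away from $n$, with constants depending only on $h$ and an upper bound for $M$. Proposition~\ref{prop:cpt} therefore gives the following, with $I(0)=0$.

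\begin{corollary}[Properness]\label{cor:proper}
A set $Q\subset L^2$ is precompact in $H^s$ if and only if $\{(\sqrt{I_n(u)})_n:u\in Q\}$ is precompact in $\ell^2_s$.
\end{corollary}

\begin{proposition}\label{prop:unique}
The actions determine $v$, $\Omega$ and $P_\pm$.
\end{proposition}

\begin{proof}
Let $u,\tilde u$ have the same actions and put $w(\eta)=a^{-1}\int_{-\infty}^\eta(v-\tilde v)$. Then $w(\pm\infty)=0$. Suppose that $w$ has a positive maximum at $\eta_0$. Then $w(\eta_0)-w(\eta_0+r)=O(|r|^{3/2})$. Integrating by parts in \eqref{eq:rep} and letting $E\to\eta_0$, we find that $\tilde N(\eta_0)-N(\eta_0)$ equals
\[
 w(\eta_0)+\int_\R\bigl(w(\eta_0)-w(\eta_0+r)\bigr)\Bigl(\frac h{2\sinh^2hr}+\frac a{\pi r^2}\Bigr)dr>0 .
\]
But then
\[
 \frac1a\int_{-\infty}^{\eta_0}v\le\sum_{n\le N(\eta_0)}I_n\le\sum_{n<\tilde N(\eta_0)}I_n\le\frac1a\int_{-\infty}^{\eta_0}\tilde v,
\]
a contradiction. By symmetry $w=0$, and \eqref{eq:rep} concludes.
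\end{proof}

We also record that
\begin{equation}\label{eq:ratio}
 \|f\|\le\|g\|\ \text{ on }\overline{\Omega_-},\qquad\|g\|\lesssim\|f\|\ \text{ on }\overline{\Omega_+},\qquad\|\psi\|\lesssim\jb E\|f\|\ \text{ on }\Omega .
\end{equation}
The first inequality is \eqref{eq:diss} with $p\ge v$. Where $v\ge a/2$, the others follow from \eqref{eq:gf}. Where $v\le a/2$ they follow from \eqref{eq:diss}, because $p\le v$ on $\Omega_+$, and $v\gtrsim|y|\jb E^{-2}$ on $\Omega_-$ by \eqref{eq:rep}.

\subsection{High energies}\label{ss:high}
Write $L$, $\la_n$, $f_n$ for the objects of Lemma~\ref{lem:L} at $\xi=0$. Let $\cB_n$ be the box
\[
 |\Re\la-\la_n|<\tfrac23,\quad|\Im\la|<Y+a+2,\quad|\Re k|<\tfrac23,\quad|\Im k|<\tfrac43a .
\]
Since $\la_{n+1}-\la_n\to1$, these boxes cover, modulo $\sigma$, the part of $\overline{\cC^+}$ where $y\ge-Y-1$ and $|\eta|$ is large. The operator $Zf=(e^{-h|m|}\ip f{S^mu})_m$ is Hilbert--Schmidt from $L^2$ to $\ell^2$. Put
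\[
 \delta_n^2=\sum_j\jb{j-n}^{-2}\|Zf_j\|^2 .
\]
Each $\delta_n$ is continuous in $u$ and $\sum\delta_n^2=C_hM$. By Dini's theorem this series converges uniformly on compact sets.

\begin{lemma}\label{lem:high}
For large $|n|$, the solutions at $P\in\cB_n$ are
\[
 \psi=\bigl(c_1f_n,\ \sqrt{2h}\,e^{-hk}c_2\bigr)+c_1r_1(P)+c_2r_2(P),\qquad\cM(P)c=0,
\]
where $r_1,r_2=O(\delta_n)$ in $L^2\oplus L^2$ and
\[
 \cM=\begin{pmatrix}\alpha&\beta\\ \beta^*&\gamma\end{pmatrix}=\begin{pmatrix}\la_n-\la&0\\0&e^{-2hk}-1\end{pmatrix}+O(\delta_n),\qquad\beta=\ip u{f_n}+O(\delta_n^2).
\]
All terms are holomorphic, the bounds hold for their derivatives, and $\cM$ is Hermitian for real $P$.
\end{lemma}

\begin{proof}
Put $c_1=\ip f{f_n}$ and $c_2=\hat\phi(0)$. Eliminating the other modes of $\phi$ turns \eqref{eq:sp} into
\[
 (L+B-\la)f+c_2u=0,\qquad\ip fu+(e^{-2hk}-1)c_2=0,
\]
where
\[
 B=\sum_m\bigl(1_{m\ne0}K(m+k)-F(m)\bigr)\ip\cdot{S^mu}S^mu=Z^*O(1)Z .
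\]
Let $R_n$ be $(L-\la)^{-1}$ on $f_n^\perp$ and $0$ on $f_n$. On a slightly larger box, $\|R_nZ^*\|+\|Zf_n\|\lesssim\delta_n$. So
\[
 f=c_1f_n-(1+R_nB)^{-1}R_n(c_1Bf_n+c_2u).
\]
The two remaining scalar equations form the Schur complement $\cM$. For $g$ use $\|g-\hat g(0)\|\lesssim\|Zf\|$, and for the derivatives use Cauchy's estimates.
\end{proof}

The equations $\alpha=\gamma=0$ have a unique solution $P_n=(\la_n,0)+O(\delta_n)$ in $\cB_n$, and it is real. Set $b_n=\beta(P_n)$. By \eqref{eq:ratio}, $|c_1|\lesssim|c_2|$ over $\overline{\Omega_-}$, so $\gamma=O(\delta_n)$ there. Likewise $\alpha=O(\delta_n)$ over $\overline{\Omega_+}$. Following $P_\pm$ along vertical lines, we obtain
\begin{equation}\label{eq:far}
 k_-=o(1),\qquad\la_+=\Lambda(\pm\infty)+o(1)\qquad(\eta\to\pm\infty,\ y\ge-Y).
\end{equation}

\begin{lemma}\label{lem:closed}
For large $|n|$, $I_n=0$ if and only if $b_n=0$.
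\end{lemma}

\begin{proof}
By Proposition~\ref{prop:unif}, $G_n$ is empty exactly when there is a node at which $N=n$. Modulo $\sigma$, the distant nodes are the points $P_m$ with $b_m=0$. At such a point $E=\la_m+o(1)$, so the integer $N=E-\la_+-k_-$ equals $m$ by \eqref{eq:far}.
\end{proof}

\section{The Birkhoff map}\label{S:4}

Let $\Gr$ be the Dirichlet Green operator of $-\Delta$ on $\Omega$. We use the maximum principle for subharmonic functions that are bounded above by $C\log(2+|E|)$, with the boundary condition required only outside a discrete set. It holds because $\Re\sqrt{i(E-ia)}$ is a barrier at infinity and discrete sets are polar.

For a local holomorphic family of nonzero solutions put
\[
 \kappa_\psi=\Delta\log\|\psi\|,\qquad\kappa_f=\Delta\log\|f\|=2\operatorname{dist}(\p_Ef,\C f)^2/\|f\|^2 .
\]
These \emph{curvatures} are nonnegative functions on $\Omega$, independent of the family. They have smooth densities in the boundary charts. So their Green potentials, when finite, vanish on $\p\Omega$.

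\subsection{Normalised solutions}

\begin{lemma}\label{lem:ell}
There are $r,c_0>0$ such that, for each $P_0\in\cC^+$ with $y\ge-Y-1$, some linear functional $\ell$ of norm $1$ satisfies $|\ell(\psi)|\ge c_0\|\psi\|$ for all solutions at points of $\cC^+$ within distance $r$ of $P_0$.
\end{lemma}

\begin{proof}
It suffices to find $r,c_0$ along a subsequence of any sequence of potentials and centres $P_0$. Using $\sigma$, we may assume that the potentials converge, and that the centres either converge or lie in boxes $\cB_n$ with $|n|\to\infty$. Use \eqref{eq:dM} in the first case and Lemma~\ref{lem:high} in the second. After translation and extraction, the matrices $\cM$ converge on a fixed ball. Also $|c|\asymp\|\psi\|$, and $c$ is a bounded linear function of $\psi$, independent of $P$, up to a relative error that is as small as we wish for small $r$, far along the sequence.

If the limit matrix has a one-dimensional kernel at the centre, the direction of $c$ is almost constant and we are done. Otherwise it is a $2\times2$ matrix that vanishes at the centre. Its differential there is diagonal, and the two diagonal entries are independent real linear forms. So along the sequence there is a nearby real point $P_*$ with $\alpha=\gamma=0$. Changing a phase, assume $b:=\beta(P_*)\ge0$. Let $\rho=|P-P_*|$. Given $\eps>0$, on a small ball and far along the sequence,
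\[
 \beta,\ \beta^*=b+O(\eps\rho),\qquad(\alpha,\gamma)=A(P-P_*)+O(\eps\rho),
\]
where $A$ is real and $A^{\pm1}=O(1)$. On the curve $\alpha\gamma=\beta\beta^*$, so $b\lesssim\rho$.

Suppose that $|c_1\mp ic_2|\le\eps|c|$ at a point $P\in\cC^+$ of this ball. Then $\cM c=0$ gives
\[
 P-P_*=\pm ibX+O(\eps\rho),\qquad X=A^{-1}(1,-1),
\]
and in particular $b\asymp\rho>0$. On $\cC^+$ the vector $\Im P$ lies in the quadrant $\{\Im\la<0<\Im k\}$. For small $\eps$, this quadrant cannot contain both $X+O(\eps)$ and $-X+O(\eps)$. So one of $|c_1\mp ic_2|$ is at least $\eps|c|$ at all points of $\cC^+$ in the ball.
\end{proof}

\begin{proposition}\label{prop:G}
The potential $\Gr\kappa_\psi$ is bounded.
\end{proposition}

\begin{proof}
Let $A$ be large. Choose a locally finite, $\sigma$-invariant set of centres $P_0$ that is $A^{-1/2}$-dense in $\cC^+\cap\{y\ge-Y-1\}$, with functionals $\ell$ compatible with $\sigma$. Consider the functions
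\begin{gather*}
 \log\frac{\|\psi\|}{|\ell(\psi)|}-A|P-P_0|^2\qquad(|P-P_0|<r),\\
 \log\frac{\|\psi\|}{c_0|\hat g(0)|}-A(y+Y+1)_+^2\qquad(y<-Y),
\end{gather*}
the last one evaluated at $P_-(E)$. The logarithms are nonnegative and bounded, by Lemma~\ref{lem:ell} and \eqref{eq:deep}. At each point one of these functions is $\ge-1$. For large $A$, each is $<-1$ near the edge $|P-P_0|=r$ or $y=-Y$ of its domain. Their maximum $V$ is therefore a bounded continuous function on $\Omega$, equal to the last function for $y\le-Y-1$. Since a maximum of subsolutions is a subsolution,
\[
 \Delta V\ge\kappa_\psi-C\bigl(|k'|^2+1_{y>-Y-2}\bigr).
\]
Now $\Delta v^2=2|k'|^2$. So $V_1=V+Cv^2+C(y+Y+2)_+^2$ is bounded and $\Delta V_1\ge\kappa_\psi$. The Riesz decomposition gives $\Gr\kappa_\psi\le\sup V_1-V_1$.
\end{proof}

For any local family, $\log\|\psi\|+\Gr\kappa_\psi$ is harmonic. So on the simply connected domains $\Omega_\pm$ there are holomorphic solutions $\psi_\pm=(f_\pm,g_\pm)$ at $P_\pm$ with
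\[
 \log\|\psi_\pm\|=-\Gr\kappa_\psi .
\]
We call them \emph{normalised}. Each is unique up to a unimodular constant. They continue across the open gaps, where
\begin{equation}\label{eq:jump}
 \psi_-=e^{i\varphi_n}S^n\psi_+\quad\text{on }G_n,\qquad\varphi_n\in\R/2\pi\Z .
\end{equation}
We have $\|\psi_\pm\|\asymp1$, and $\|\psi_\pm\|=1$ on $\p\Omega$. By the maximum principle, these two properties characterise the normalised pairs among those satisfying \eqref{eq:jump}. By reflection, $\psi_\pm$ extend holomorphically in the boundary charts.

\subsection{The gauge}
It remains to fix the two constants. Let $U$ be the least harmonic majorant on $\Omega$ of $\log\|f_\pm\|$. By \eqref{eq:ratio},
\begin{equation}\label{eq:U}
 -C\log(2+|E|)\le\log\|f_\pm\|=U-\Gr\kappa_f\le U\le0 .
\end{equation}
By \eqref{eq:diss}, the boundary values of $\|f_\pm\|$ and $\|g_\pm\|$ are determined by $v$. So $U$ depends only on the actions. Let $\fm$ be the holomorphic function on $\Omega_+$ with $|\fm|=e^U$ and $\fm(ia/2)>0$.

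\begin{lemma}\label{lem:tail}
As $T\to\infty$, $\iint_{\Omega\cap\{|E|>T\}}v\,\kappa_f\,d\eta\,dy\to0$.
\end{lemma}

\begin{proof}
For $y\le-Y$ take $\hat g(0)=1$. Then $\|f\|^2\asymp v/|y|$, so the inequalities of Harnack and Cauchy give $\kappa_f\lesssim y^{-2}$. Here $v$ is the Poisson integral of a function in a compact subset of $L^1$, which settles this region.

It remains to show that $\cB_n$ contributes $O(\delta_n^2)$. Let $\rho=|P-P_n|\asymp|\alpha|+|\gamma|$. As in Lemma~\ref{lem:ell}, $|\beta|+|\beta^*|\lesssim\rho$ on the curve. A dot denotes differentiation along a unit tangent vector to the curve. If $|\alpha|\ge|\gamma|$, take $c=(-\beta,\alpha)$; then $\dot f=O(\delta_n)$. If $|\gamma|\ge|\alpha|$, take $c=(\gamma,-\beta^*)$; then $\dot f-(\dot\gamma/\gamma)f=O(\delta_n)$. In both cases $\|\psi\|\asymp\rho$. By \eqref{eq:diss} and \eqref{eq:gf}, $v\|\psi\|^2/\|f\|^2\lesssim v+p\lesssim\rho$. Hence
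\[
 v\,\kappa_f\,d\eta\,dy\lesssim\delta_n^2\,\rho^{-1}\,d\mathrm{Area}.
\]
The curve has bounded area in $\cB_n$, being the zero set of a function uniformly close to $(\la_n-\la)(e^{-2hk}-1)$ on a larger box. By the monotonicity formula for analytic curves, its area in $\{\rho<r\}$ is $O(r^2)$. So $\int\rho^{-1}d\mathrm{Area}\lesssim1$.
\end{proof}

\begin{proposition}\label{prop:gauge}
The functions $g_-(iy)$ as $y\to-\infty$, and $(f_+/\fm)(\eta+ia)$ as $\eta\to-\infty$, converge in $L^2$ to unimodular constants. The convergence is uniform on compact sets of nonzero potentials.
\end{proposition}

\begin{proof}
Outside a large disc we have $|\hat g_-(0)|\asymp1$ on $\overline{\Omega_-}$, by \eqref{eq:deep}, \eqref{eq:far} and $|c_1|\lesssim|c_2|$. For real $\eta$ with $C\delta_n\le|\eta-\la_n|\le\frac35$, Lemma~\ref{lem:high} gives $\|f_-\|\lesssim\delta_n/|\eta-\la_n|$. If $C$ is large, \eqref{eq:ratio} shows that such an $\eta$ is not in a gap, so $\|\psi_-\|=1$ there. Hence $\vartheta=\log|\hat g_-(0)|$ satisfies
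\[
 \int_{|\eta-\la_n|\le3/5}|\vartheta|\,d\eta\lesssim\delta_n .
\]
Subtract from $\log\hat g_-(0)$ the Cauchy integral whose real part equals $\vartheta$ on the distant part of $\R$. At $E=iy$ this integral is $O(\sum\delta_n/(|n|+|y|))=O(|y|^{-1/2})$. The remainder has a bounded real part that vanishes on the distant part of $\R$. By reflection it is holomorphic at infinity, with uniform bounds. Together with \eqref{eq:deep}, this proves the first claim.

On $\Gamma$ we have $f_+/\fm=e^{i\theta(\eta)}f_0(\xi)$ with $\eta=\xi+\Lambda(\xi)$. Since $\ip{f_0'}{f_0}=0$, the Cauchy--Riemann equation and \eqref{eq:U} give $|\theta'|=|\p_y\Gr\kappa_f|$. So $\int_{-\infty}^{-T}|\theta'|$ is the flux of $\Gr\kappa_f$ through $\Gamma\cap\{\eta<-T\}$. Split $\kappa_f$ at the circle $|E-ia|=T_0$. The harmonic measure of $\Gamma$ is $v/a$, so the outer part contributes at most $a^{-1}\iint_{|E-ia|>T_0}v\kappa_f$. This is small for large $T_0$ by Lemma~\ref{lem:tail}. By \eqref{eq:U} and the maximum principle, the potential of the inner part is at most $C(T_0)$ times the harmonic measure of the circle in $\{y<a,\ |E-ia|>T_0\}$. That harmonic measure is $O((a-y)/|E|^2)$ at infinity, so the inner part contributes $O_{T_0}(1/T)$. Thus $\theta$ converges uniformly.
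\end{proof}

\begin{convention}[Gauge]\label{conv}
We choose $\psi_\pm$ so that both limits in Proposition~\ref{prop:gauge} equal $1$. Then \eqref{eq:jump} defines $\varphi_n$ whenever $I_n>0$, and \eqref{eq:zeta} defines $\Phi(u)$. We set $\zeta_n=0$ if $I_n=0$, and $\Phi(0)=0$.
\end{convention}

\begin{theorem}[Continuity]\label{thm:cont}
The map $\Phi:L^2\to\ell^2$ is norm-preserving and continuous.
\end{theorem}

\begin{proof}
By Proposition~\ref{prop:trace} it suffices to prove $\varphi_n(u_j)\to\varphi_n(u)$ when $u_j\to u$ and $I_n(u)>0$. Locally on $\Omega(u)$, write $\psi_\pm(u_j)$ as scalar multiples of convergent families of solutions. By Proposition~\ref{prop:G} the scalars are bounded above and below. So a subsequence converges to a pair of solutions for $u$, with norms $\asymp1$, that satisfies \eqref{eq:jump} with the limits of the angles.

Consider a point of $\p\Omega(u)$ that is neither an edge nor a node. Near it the curves $\cC(u_j)$ are graphs over a fixed disc in the $E$-plane, whose horizontal diameter lies in $\p\Omega(u_j)$. The moduli of the scalars are prescribed on the diameter by $\|\psi_\pm(u_j)\|=1$. By reflection the convergence extends across it, and the limit pair has norm $1$ there. So the limit pair is normalised. The same argument, with \eqref{eq:U}, gives $U(u_j)\to U(u)$ and $\fm(u_j)\to\fm(u)$, up to $\Gamma$. By the uniformity in Proposition~\ref{prop:gauge}, the limit pair obeys Convention~\ref{conv}. It is therefore $\psi_\pm(u)$.
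\end{proof}

\section{Bijectivity of the Birkhoff map}\label{S:5}

\subsection{Injectivity}\label{ss:inj}

\begin{theorem}\label{thm:inj}
If $\Phi(u)=\Phi(\tilde u)$, then $u=\tilde u$.
\end{theorem}

\begin{proof}
By Proposition~\ref{prop:unique}, $u$ and $\tilde u$ have the same $\cC^+$, $P_\pm$ and $\fm$. As the angles agree, the rule $S^j\psi_\pm\mapsto S^j\tilde\psi_\pm$ defines a single-valued holomorphic linear map $\psi\mapsto\tilde\psi$ between the lines of solutions over $\cC^+$. It satisfies $\|\tilde\psi\|\asymp\|\psi\|$. It extends to the boundary, where $\|\tilde g\|=\|g\|$.

By \eqref{eq:green}, the kernel
\[
 \cS(\psi,\psi')=\frac{\ip g{g'}}{\la-\bar\la'}=-\frac{h\ip f{f'}}{\sinh(h(k-\bar k'))}
\]
is defined when either denominator is nonzero, and $\cS(\psi',\psi)=-\overline{\cS(\psi,\psi')}$. Fix solutions $\psi',\psi''$ at $P',P''\in\cC^+$. Consider on $\cC^+$ the differential
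\[
 \varpi=\cS(\tilde\psi,\tilde\psi'')\,\cS(\psi',\psi^*)\,\frac{dE}{\ip g{g^*}-\ip f{f^*}} .
\]
It does not depend on the choice of $\psi$ at $P$ and $\psi^*$ at $\bar P$. By Proposition~\ref{prop:unif} the last factor is holomorphic, and by \eqref{eq:dM} it equals $d\la/\ip g{g^*}=-dk/\ip f{f^*}$. So the only pole of $\varpi$ is $P'$, with residue $-\cS(\tilde\psi',\tilde\psi'')$. On the boundary we may take $\psi^*=(f,\pm g)$. So $\varpi$ is regular in the boundary charts, and on the boundary
\begin{equation}\label{eq:bdry}
 \varpi=\cS(\tilde\psi,\tilde\psi'')\,\cS(\psi',\psi)\,\frac{d\la}{\|g\|^2},\qquad\la\in\R .
\end{equation}

For large $|P|$, the product of the two kernels is at most a constant times $\|\psi\|\|\psi^*\|\min(|\la|^{-2},e^{-2h|k|})$. So we may sum $\varpi$ over $\sigma$-orbits and obtain a differential on $\Omega$. Apply the residue theorem in the part of $\Omega$ bounded by the lines $\eta=\la_{\pm n}+\frac12$ and $y=-n$. On these lines, by Lemma~\ref{lem:high} and \eqref{eq:deep}, $\psi$ and $\psi^*$ are both close to multiples of one vector, of the form $(f_m,0)$ or $(0,1)$ up to a power of $S$. So $|\ip g{g^*}-\ip f{f^*}|\gtrsim\|\psi\|\|\psi^*\|$ there. Separating the terms with $|k|\le n^{1/2}$ from the rest, we see that the sum is $O(n^{-3/2})|dE|$. The three segments have length $O(n)$, so they do not contribute in the limit. Hence
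\[
 -2\pi i\,\cS(\tilde\psi',\tilde\psi'')=\lim_{n\to\infty}\int\varpi,
\]
where the integral is over the part of the boundary with $\la_{-n}+\frac12<\eta<\la_n+\frac12$.

Now exchange $u$ with $\tilde u$ and $P'$ with $P''$. This replaces \eqref{eq:bdry} by its complex conjugate. Therefore $\cS(\tilde\psi',\tilde\psi'')=\cS(\psi',\psi'')$, that is,
\[
 \ip{\tilde f'}{\tilde f''}=\ip{f'}{f''},\qquad\ip{\tilde g'}{\tilde g''}=\ip{g'}{g''}.
\]
Take $\psi''=S^j\psi_+/\fm$, then $\psi''=S^j\psi_-$, and pass to the limits of Convention~\ref{conv}. We find that $\tilde\psi'$ and $\psi'$ have the same Fourier coefficients. By \eqref{eq:sp}, $(\bar u-\bar{\tilde u})f_+=0$. Since $f_+/\fm\to1$ along $\Gamma$, we get $u=\tilde u$.
\end{proof}

\subsection{Surjectivity and the homeomorphism}\label{ss:surj}

\begin{lemma}\label{lem:mfd}
Let $u_0\ne0$ have finitely many open gaps. For all large $J$, the set $\mathcal U_J$ contains a submanifold of $H^1$ through $u_0$ of real dimension $2(2J+1)$.
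\end{lemma}

\begin{proof}
By Corollary~\ref{cor:proper}, $u_0\in H^1$. Replace $(u,\bar u)$ by independent functions $(u,w)$ in a small complex ball of $H^1\times H^1$ about $(u_0,\bar u_0)$. Then $L=D+uF(D)w$ is a small bounded perturbation of a self-adjoint operator with $1$-separated simple eigenvalues. Its rank-one Riesz projections $\Pi_n$ and its reduced resolvents $R_n$ are holomorphic in $(u,w)$ and uniformly bounded on the boxes.

Let $\mu=\int uw$, and let $\chi$ be the primitive of $uw-\mu$ with mean zero. Put $\epsilon_n=e^{inx}$ for $n<0$ and $\epsilon_n=e^{inx-i\chi}$ for $n\ge0$. The Fourier tail of an $H^1$ function beyond $|n|/2$ is $O(1/|n|)$ in $L^2$. Hence
\[
 \|(L-n-\mu1_{n\ge0})\epsilon_n\|\lesssim|n|^{-1},
\]
and the same holds for the transpose of $L$ and $\epsilon_n^{-1}$. Since $\|LS^mu\|\lesssim\jb m$, we also have $\|R_nS^mu\|+\|\Pi_nS^mu\|\lesssim\jb m/|n|$, and likewise for the transposes and $w$. So the reduction of Lemma~\ref{lem:high} goes through with $\delta_n$, $f_n$, $\ip f{f_n}$ replaced by $|n|^{-1}$, $\Pi_n\epsilon_n$, $\int\epsilon_n^{-1}\Pi_nf$. For $w=\bar u$ this only multiplies $b_n$ by a nonzero number. Writing $1-\Pi_n=(L-\la)R_n$ at $\la=n+\mu1_{n\ge0}$, we get
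\[
 b_n=\int\epsilon_n^{-1}\Pi_nu+O(n^{-2})=\int\epsilon_n^{-1}u+O(n^{-2}).
\]
These functions are holomorphic in $(u,w)$, so the differentials of the remainders are also $O(n^{-2})$.

Set $b_n=0$ for the finitely many remaining $n$. Then $u\mapsto(b_n)$ is a smooth map into $\ell^2_1\simeq H^1$. Up to a compact operator, its differential at $u_0$ is
\[
 \dot u\mapsto(1-\Pi)\dot u+\Pi(e^{i\chi}\dot u).
\]
The commutator $[\Pi,e^{i\chi}]$ is compact on $H^1$, so changing the sign of $\chi$ gives a parametrix. Deforming $\chi$ to $0$ shows that the index is $0$. Hence, for large $J$, the map $u\mapsto(b_n)_{|n|>J}$ is a submersion at $u_0$, with a kernel of real dimension $2(2J+1)$. Closed balls of $H^1$ are compact in $L^2$, so Lemma~\ref{lem:closed} applies uniformly near $u_0$. It identifies the zero set of this map with a neighbourhood of $u_0$ in $\mathcal U_J$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A} for $h<\infty$]
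The map $\Phi$ is continuous, injective and proper, by Theorems~\ref{thm:cont} and~\ref{thm:inj} and Corollary~\ref{cor:proper}. So it is a homeomorphism onto a closed subset of $\ell^2$.

Let $V_J\simeq\C^{2J+1}$ be the sequences supported in $|n|\le J$. Suppose $\Phi(u_0)\in V_{J_0}\setminus\{0\}$. For large $J$, $\Phi$ maps the manifold of Lemma~\ref{lem:mfd} continuously and injectively into $V_J$. By invariance of domain, its image is a neighbourhood of $\Phi(u_0)$ in $V_J$. Thus the range of $\Phi$ meets the connected set $V_{J_0}\setminus\{0\}$ in an open and closed subset.

This subset is nonempty for large $J_0$. Indeed, for a constant $u$, \eqref{eq:const} shows that $\Sigma$ is the range of $\xi+|u|^2K(\xi)$ on $\R\setminus\{0\}$. This is a union of two half-lines, so only one gap is open. Hence the range of $\Phi$ contains every $V_J$. Being closed, it is all of $\ell^2$.

By Corollary~\ref{cor:proper}, $\Phi$ and $\Phi^{-1}$ exchange the precompact subsets of $H^s$ and $\ell^2_s$. Together with their continuity for $s=0$, this gives their continuity for every $s$.
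\end{proof}

\subsection{Infinite depth}\label{ss:inf}
Let $h=\infty$. Then $L=L(0)=D+u\Pi\bar u$, and $L(\xi)=L+\xi\ip\cdot uu$ for $-1\le\xi\le0$. With $\la_n=\la_n(0)$ and $f_n=f_n(0)$, define
\[
 I_n=\Lambda(n)-\Lambda(n-1)=\la_n-\la_{n-1}-1,\qquad\zeta_n=\sqrt{I_n}\,e^{i\arg\ip u{f_n}} .
\]
We use the following result.

\begin{theorem}[{\cite[Thms.~1.1, 1.2]{B2}}]\label{thm:Bad}
For $u\in L^2_+$, let $(\la_n,f_n)_{n\ge0}$ be the eigenvalues and unit eigenfunctions of $L|_{L^2_+}$, with $\ip1{f_0}>0$ and $\ip{Sf_{n-1}}{f_n}>0$. Put $\la_{-1}=-1$. Then $u\mapsto(\zeta_n)_{n\ge0}$ is a homeomorphism from $L^2_+$ onto $\ell^2(\mathbb N_0)$. The flow multiplies $\zeta_n$ by $\exp(-it\sum_{j=0}^{n-1}(2\la_j+1))$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:A} for $h=\infty$]
Put $X_n(\xi)=\ip u{f_n(\xi)}$ on $[-1,0]$. Then $\la_n'=|X_n|^2$ and
\[
 X_n'=X_n\sum_{m\ne n}\frac{|X_m|^2}{\la_n(\xi)-\la_m(\xi)} .
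\]
So either $X_n\equiv0$, $I_n=0$ and $f_n(\xi)$ is constant, or $X_n$ never vanishes and has constant argument. By Lemma~\ref{lem:L}, $\Phi$ is well defined, norm-preserving and continuous in each coordinate, hence continuous. Corollary~\ref{cor:proper} holds, because $\nu_u$ is a sum of measures of masses $I_n$ supported in $[n-1,n+M]$.

For nonreal $z$, the $\xi$-derivative of $\log(1+\xi\ip{(L-z)^{-1}u}u)$ is $\ip{(L(\xi)-z)^{-1}u}u=\sum\la_n'(\xi)/(\la_n(\xi)-z)$. Hence
\[
 1-\sum_n\frac{|X_n(0)|^2}{\la_n-z}=\prod_n\Bigl(1-\frac{I_n}{\la_n-z}\Bigr),\qquad\la_n=n+\sum_{m\le n}I_m .
\]
So $\Phi(u)$ determines all $\la_n$ and $X_n(0)$. If $\Phi(u)=\Phi(\tilde u)$, the unitary map $f_n\mapsto\tilde f_n$ sends $u$ to $\tilde u$ and intertwines the operators $L(\xi)$, $-1\le\xi\le0$. It therefore sends $f_n(-1)=Sf_{n-1}$ to $S\tilde f_{n-1}$. So it commutes with $S$, and it fixes $1=\lim_{n\to-\infty}S^{-n}f_n$. It is the identity, and $u=\tilde u$.

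If $u\in L^2_+$, then $f_0(\xi)=1$ for $\xi\le-1$, so $f_n=e^{inx}$ and $I_n=0$ for $n<0$. The identity $I_n\ip{f_n(-1)}{f_n(0)}=\overline{X_n(-1)}X_n(0)$ and the alternative above give $\ip{Sf_{n-1}}{f_n}>0$. So $\Phi|_{L^2_+}$ is the map of Theorem~\ref{thm:Bad}. Replacing $u$ by $Su$ replaces $L(\xi)$ by $L(\xi-1)$, so $\zeta_n(Su)=\zeta_{n-1}(u)$. Hence the range of $\Phi$ contains all finitely supported sequences. We conclude by properness, as for $h<\infty$.
\end{proof}

\section{Linearization of the flow and almost periodicity}\label{S:6}

\subsection{The frequencies}
Let $h<\infty$ and $u\ne0$.

\begin{lemma}\label{lem:q}
There is a unique harmonic function $q$ on $\Omega$ with
\[
 |q-2\eta p|\lesssim\mathfrak b:=v(a-v)+\log(1+p).
\]
It depends only on the actions. If $u_j\to u$, then $q(u_j)\to q(u)$ locally uniformly on $\Omega(u)$.
\end{lemma}

\begin{proof}
We have $-\Delta\mathfrak b=2|\nabla v|^2+|\nabla p|^2/(1+p)^2\gtrsim|\nabla v|$. For $y\ge-Y$ this follows from $|\nabla v|+|\nabla p|\ge1$. For $y\le-Y$ we also use $|\nabla v|\lesssim y^{-2}$, which follows from \eqref{eq:rep}. Thus $\Gr|\nabla v|\lesssim\mathfrak b$, and $q=2\eta p+4\Gr(\p_\eta v)$ has the required properties. Uniqueness is the maximum principle. Continuity follows from normal families and uniqueness.
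\end{proof}

On $\R$ we have $q=2Nv+O(v)$. Define on $\Omega_\pm$
\begin{align*}
 \Theta_+(E)&=-\frac1a\int_\R\Bigl(K(E-\eta')q(\eta')-2\min(N(\eta'),0)v(\eta')\Bigr)d\eta',\\
 \Theta_-(E)&=-E^2+\frac1\pi\int_\R\frac{q(\eta')}{E-\eta'}\,d\eta' .
\end{align*}
For fixed $E$ both integrands are $O(v)$, so $\Theta_\pm$ depend continuously on $u\in L^2$. Moreover $\Im\Theta_\pm=q$. On $\Omega_+$ this is Poisson's formula. On $\Omega_-$ it follows from the maximum principle, because $\eta v$ differs from the Poisson integral of its boundary values by $O(M)$. Hence $\Theta_\pm$ continue across the open gaps, and
\begin{equation}\label{eq:omega}
 \omega_n:=(\Theta_+-\Theta_-)|_{G_n}
\end{equation}
is a real constant. It depends only on the actions, and by Theorem~\ref{thm:A} it is continuous on $\{I_n>0\}$. For $u\in H^{1/2}$, dominated convergence gives
\begin{equation}\label{eq:Thlim}
 \lim_{y\to-\infty}\bigl(\Theta_-(iy)+(iy)^2\bigr)=0,\qquad\lim_{\eta\to-\infty}\Theta_+(\eta+ia)=-\cR .
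\end{equation}

\subsection{The motion of the angles}

\begin{proposition}\label{prop:lin}
If $h<\infty$, then \eqref{eq:rot} holds for every solution that is continuous in time with values in $H^{10}$.
\end{proposition}

\begin{proof}
Write the equation as $iu_t=D^2u+2Wu$ with $W=DK(D)|u|^2$. Comparing symbols,
\[
 e^{-2hD}W=\bar W=W-D|u|^2,
\]
and $W^\flat=e^{-hD}W$ is real with mean $M/2h$. Fix $E\in\Omega_\pm$. Let $(f,\phi)$ be a $C^1$ family of nonzero solutions at the point $P(t)$ over $E$. Put $\nabla=D-\la$, $\phi^\sharp=e^{-2h(D+k)}\phi=\phi-\bar uf$ and
\[
 f^1=if_t+(Du)\phi-u\nabla\phi,\qquad\phi^1=i\phi_t+\nabla^2\phi+2W\phi .
\]
From $\nabla f=-u\phi$ and the equations for $u$ and $\bar u$ we get
\begin{gather*}
 \nabla f^1+u\phi^1=(-iu_t+D^2u+2Wu)\phi+i\la_tf=i\la_tf,\\
 (i\p_t+\nabla^2+2\bar W)(\bar uf)=\bar uf^1-2(D|u|^2)\phi,\\
 e^{-2h(D+k)}\phi^1=(i\p_t+\nabla^2+2\bar W)\phi^\sharp+2ihk_t\phi^\sharp .
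\end{gather*}
Together these say $\cD(P)(f^1,\phi^1)=i(\la_tf,\ 2hk_t\phi^\sharp)$. Pair with a solution at $\bar P$ and use $\la_t=-k_t$. By Proposition~\ref{prop:unif}(i), $k_t=0$. So the curve, the actions and $\fm$ are conserved.

It follows that $(f^1,\phi^1)$ is a multiple of $(f,\phi)$, at every $E\in\overline\Omega\setminus\Sigma$. By solving a scalar linear ODE we can make it zero. This transports solutions in time, holomorphically in $E$ and compatibly with $\sigma$. Let $\Psi_\pm(t)$ be the transport of $\psi_\pm(0)$. It satisfies \eqref{eq:jump} with the angles $\varphi_n(0)$, and its components obey
\begin{equation}\label{eq:ev}
 f_t=i(Du)\phi-iu\nabla\phi,\qquad g_t=i\nabla^2g+2iW^\flat g .
\end{equation}
By \eqref{eq:gf} and \eqref{eq:diss},
\[
 \p_t\log\|g\|=2\eta p-2p\,\frac{\ip{(D+\Re k)g}g}{\|g\|^2}=2\eta p+O\bigl(\sqrt{p\sin 2hv}\bigr).
\]
The error vanishes on $\p\Omega$, and it is bounded because $v\lesssim1/|y|$ on $\Omega_-$. The ratio $\|g\|/\|\psi\|$ does not depend on time. So $\log\|\Psi_\pm(t)\|-\log\|\psi_\pm(t)\|$ is harmonic on $\Omega$, vanishes on $\p\Omega$, and equals $2t\eta p+O(1)$. By the maximum principle it is $tq$. Hence there are unimodular constants $C_\pm(t)$ with
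\[
 \Psi_\pm(t)=C_\pm(t)\,e^{-it\Theta_\pm}\,\psi_\pm(t).
\]

Let $E=iy$ with $y\to-\infty$. By \eqref{eq:rep}, $Ek_-\to M/2h$. So \eqref{eq:ev} and \eqref{eq:deep} give
\[
 \p_t\log\hat g(0)=i(\la_-^2+M/h)+o(1)=iE^2+o(1).
\]
By Convention~\ref{conv} and \eqref{eq:Thlim}, $C_-=1$. Next let $\eta\to-\infty$ on $\Gamma$. Then $\la_+$ is bounded, $f$ is a multiple of $f_0(\xi)$, and $\|\phi\|=\|F(D+\xi)\bar uf\|=o(\|f\|)$. So \eqref{eq:ev} gives $\p_t\log\hat f(0)=o(1)$, and $C_+=e^{-it\cR}$. Comparing \eqref{eq:jump} for $\Psi_\pm(t)$ and for $\psi_\pm(t)$, we obtain $\varphi_n(t)=\varphi_n(0)-(\omega_n+\cR)t$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
For $h=\infty$ set
\[
 \omega_n=n^2+2\sum_m\bigl((n-m)_+-(-m)_+\bigr)I_m,
\]
which is continuous on $\ell^1$. For smooth data in $L^2_+$, \eqref{eq:rot} is Theorem~\ref{thm:Bad}. If $w$ is such a solution and $j\in\Z$, then $u=e^{-ijx-ij^2t}w(t,x+2jt)$ is also a solution. Translation by $x_0$ multiplies $\zeta_n$ by $e^{inx_0}$, so
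\[
 \zeta_n(u(t))=e^{-ij^2t+2ij(n+j)t}\zeta_{n+j}(w(t)).
\]
This gives \eqref{eq:rot} for all trigonometric polynomial data.

For $h<\infty$, Proposition~\ref{prop:lin} gives \eqref{eq:rot} for such data. By Theorem~\ref{thm:A} their $H^{10}$ norms stay bounded, so these solutions are global.

In both cases, $(t,\zeta)\mapsto(e^{-it\omega_n}\zeta_n)_n$ is continuous in each coordinate and preserves the moduli. So it is a continuous flow on every $\ell^2_s$, $s\ge0$. Also $\cR$ is continuous on $\ell^2_s$ for $s\ge\frac12$. By density and Theorem~\ref{thm:lwp}, \eqref{eq:rot} holds locally in time for every $H^s$ solution with $s\ge\frac12$. The torus $\{\zeta:|\zeta_n|^2=I_n(u_0)\text{ for all }n\}$ is compact in $\ell^2_s$. So $\|u(t)\|_{H^s}$ stays bounded, and the solution is global.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:wp}]
Part (i) has just been proved. For (ii), the extension is
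\[
 \mathsf S(t)u_0=\Phi^{-1}\bigl((e^{-it\omega_n}\zeta_n(u_0))_n\bigr).
\]
For (iii), apply \eqref{eq:nu} to the positive and negative parts of $w(E)=E$. For smooth $u$ of bounded mass this gives
\[
 -\tfrac12\cR(u)\le\sum_nnI_n=\ip{Du}u+O\bigl(1+\|u\|_{L^4}^4\bigr).
\]
Take trigonometric polynomials $u_j'\to u_0$ in $H^s$ and put
\[
 u_j=u_j'+m_j^{-1/2}(\log m_j)\,e^{-im_jx}.
\]
If the integers $m_j$ grow fast enough, then $\cR(u_j)\to\infty$. Since $s<\frac12$, we still have $u_j\to u_0$ in $H^s$. The solutions are $e^{-it\cR(u_j)}\mathsf S(t)u_j$, and $\mathsf S(t)u_j\to\mathsf S(t)u_0$ in $L^2$, locally uniformly in $t$. By the Riemann--Lebesgue lemma they tend to $0$ in $\cD'(\R\times\T)$.
\end{proof}

\begin{proof}[Proof of Corollaries~\ref{cor:ap} and~\ref{cor:fg}]
The curves $\Phi(u(t))$ and $\Phi(\mathsf S(t)u_0)$ lie in a compact torus of $\ell^2_s$. They are uniform limits of their truncations, which are trigonometric polynomials in $t$, so they are almost periodic. Since $\Phi^{-1}$ is uniformly continuous on the torus, Corollary~\ref{cor:ap} follows. Finally $\mathcal U_J=\Phi^{-1}(V_J)$, and the union of the spaces $V_J$ is a dense subset of every $\ell^2_s$. On $V_J$ the rotation \eqref{eq:rot} has at most $2J+1$ frequencies. This proves Corollary~\ref{cor:fg}.
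\end{proof}

\end{document}
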